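\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}\newcommand{\cX}{\mathcal X}
\newcommand{\sB}{\mathsf B}\newcommand{\sC}{\mathsf C}\newcommand{\sF}{\mathsf F}
\newcommand{\sG}{\mathsf G}\newcommand{\sI}{\mathsf I}\newcommand{\sJ}{\mathsf J}
\newcommand{\sM}{\mathsf M}\newcommand{\sS}{\mathsf S}
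\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}\newcommand{\jk}{\langle k\rangle}
\newcommand{\fl}{\mathrm{fl}}\newcommand{\lap}{\lessapprox}

\title[Ergodicity for the quintic NLS in infinite volume]{Ergodicity of the Gibbs measure for the one-dimensional quintic nonlinear Schr\"odinger equation in infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the defocusing quintic nonlinear Schr\"odinger flow on the real line, which was constructed by Bringmann and Staffilani, is ergodic and weakly mixing with respect to its Gibbs measure. Time averages of local observables converge at a polynomial rate, and the same rate holds for stationary weak solutions with any odd power. The proof combines localized Galilean boosts with a virial estimate for approximate eigenfunctions of the Liouville operator.
\end{abstract}

\maketitle
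\tableofcontents

\section{Introduction}

Let $p\geq 3$ be an odd integer. We consider the defocusing nonlinear Schr\"odinger equation
\begin{equation}\label{NLS}
i\partial_t u+\Delta u=|u|^{p-1}u,\qquad (t,x)\in\R\times\R,
\end{equation}
and its infinite-volume Gibbs measure $\mu$, formally given by
\[
d\mu=\mathcal Z^{-1}\exp\Big(-\int_\R \tfrac12|\partial_xu|^2+\tfrac12|u|^2+\tfrac1{p+1}|u|^{p+1}\,dx\Big)\,du .
\]
The statistical mechanics of nonlinear Schr\"odinger equations goes back to Lebowitz, Rose, and Speer \cite{LRS88}. Two questions are basic: is the Gibbs measure invariant, and is it ergodic? On the circle, invariance is due to Bourgain \cite{B94}. On the line, it was proved by Bourgain \cite{B00} for $p=3$ and by Bringmann and Staffilani \cite{BS25} for $3\leq p\leq5$.

Ergodicity is the statement that $\mu$ describes the long-time behavior of a single typical solution. It fails on the circle, where the mass is a nonconstant invariant function. On the line, mass, momentum, and energy are infinite, and this obstruction disappears. The classical ergodicity theorems for translation-invariant Hamiltonian systems concern solvable models, such as harmonic crystals \cite{LL75} and the sinh-Gordon equation \cite{M95}. Very recently, the white noise KdV flow of Killip, Murphy, and Visan \cite{KMV20}, which is completely integrable, was shown to be mixing \cite{KdV26}. In this article we prove ergodicity for the quintic equation, which has no known integrable structure. No noise, heat bath, or small parameter is introduced.

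\subsection{Main results}

For $p\in\{3,5\}$, the solutions from \cite[Theorem 1.1]{BS25} define a $\mu$-preserving flow $(\Phi_t)_{t\in\R}$, as we recall in Section \ref{sec:proof}. A \emph{local observable} is a bounded Lipschitz function on $C^0([-r,r])$ for some $r>0$.

\begin{theorem}[Ergodicity]\label{thm:main}
Let $p=5$ or $p=3$. Then the flow $\Phi_t$ is ergodic and weakly mixing with respect to $\mu$. In particular, for every $F\in L^1(\mu)$,
\[
\lim_{T\to\infty}\frac1T\int_0^TF(\Phi_t\phi)\,dt=\int F\,d\mu\qquad\text{for $\mu$-a.e. }\phi .
\]
Moreover, there is an absolute constant $c>0$ such that, for all local observables $F$, all $G\in L^2(\mu)$, and all $T\geq1$,
\begin{equation}\label{cesaro}
\frac1T\int_0^T\big|\operatorname{Cov}_\mu(F\circ\Phi_t,G)\big|^2dt\lesssim_F T^{-c}\|G\|_{L^2(\mu)}^2 .
\end{equation}
\end{theorem}

Taking $G$ to be a probability density, \eqref{cesaro} describes the return to equilibrium of a perturbed state. We deduce Theorem \ref{thm:main} from the following estimate, which has no upper restriction on $p$.

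\begin{theorem}[Time averages]\label{thm:all}
Let $p\geq3$ be odd. There exists a continuous random field $u$, stationary in time, which solves \eqref{NLS} in the sense of distributions, satisfies $\operatorname{Law}(u(t))=\mu$, and has the following property. For all local observables $F$ and all $T\geq1$,
\begin{equation}\label{twisted}
\sup_{\omega\in\R}\ \E\Big|\frac1T\int_0^Te^{-i\omega t}\Big(F(u(t))-\int F\,d\mu\Big)dt\Big|^2\lesssim_{F,p}T^{-c}.
\end{equation}
In fact, every limit point of the approximations in Section \ref{sec:proof} has these properties.
\end{theorem}

Thus the spectral measures of centered local observables are uniformly H\"older continuous.

Let us describe the proof. Suppose that $\psi$ is an eigenfunction of the Liouville operator. A Galilean boost with velocity $v$, applied only in the region $|x|\lesssim R$, hardly changes $\mu$ if $|v|\ll R^{-1/2}$. Inside this region, it adds a translation with speed $2v$ to the dynamics. If $\psi$ can be localized to $|x|\lesssim R$ with an error $\ll R^{-1/2}$ in the eigenvalue equation, it follows that $\psi$ is translation-invariant, and hence constant.

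The difficulty lies in the localization. Pathwise estimates as in \cite{BS25} only confine the domain of dependence at time $t$ to a region of doubly exponential size, whereas we need size $o(t^2)$. We therefore do not estimate differences of solutions at all. For the linear equation, the Wiener chaos expansion represents $\psi$ as a state of free Schr\"odinger particles, and the region on which $\psi$ depends ends at the outermost particle. The distance of this particle from the origin is a convex function of time, so it cannot leave at high speed and later return. We turn this observation into a virial identity for the nonlinear equation (Lemma \ref{lem:virial}). The chaos expansion is replaced by a Langevin dynamics whose speed grows exponentially in $|x|$.

Particles of speed at most $N$ cause a localization error of size $N/R$. For faster particles, the virial identity bounds the error by the rate at which the nonlinearity turns them around. Since $u$ only has the regularity of Brownian motion, a commutator estimate bounds this rate by roughly $N^{-1/2}$. A normal form improves this to roughly $N^{-1}$, which is exactly borderline. The final gain, to $N^{-1-c}$, comes from an integration by parts under the Gibbs measure and a cancellation in the resonant four-wave interactions (Subsection \ref{sec:force}).

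\subsection{Further comments}

First, we do not prove mixing, that is, decay of correlations without the time average in \eqref{cesaro}. We also make no claim about pathwise uniqueness when $p\geq7$.

Second, general results on commuting flows \cite{PS71} give ergodicity along all but countably many directions in space-time; see also \cite{AD23}. They give no information about the time direction itself.

Third, several ingredients have well-known ancestors. The use of a slowly varying symmetry is modeled on Mermin's argument against crystalline order \cite{M68}. Positive commutators for Liouville operators were developed for systems coupled to a free reservoir \cite{FM04,M01}; for classical systems of this type, see \cite{JP98}. Convex functions of many-particle configurations are a basic tool in scattering theory \cite{G90}. Commutators of a vector field with a diffusion semigroup appear in \cite{AT14}. We also use the calculus of \cite{BGL14,HS94}, normal forms \cite{S85}, and the bilinear estimate for transversal waves \cite{B98}.

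\section{Preliminaries}

We fix absolute constants $0<\delta\ll\theta\ll1$ and put $\kappa=\theta/100$. The parameter $R$ is large, and
\[
\ell=R^{0.45},\qquad L\geq R^2,\qquad \varepsilon=e^{-L},\qquad K(x)=(R^4+x^2)^\delta .
\]
All implicit constants are independent of $R$ and $L$. We identify $\C$ with $\R^2$ and regard $L^2(\R;\C)$ as a real Hilbert space. We write $J=-i$, $k=-i\partial_x$, and $S(s)=e^{sJk^2}$. The function $\chi\colon\R\to[0,1]$ is smooth, equals one on $[-1,1]$, and is supported in $[-2,2]$.

\subsection{The truncated equation}\label{sec:trunc}

Let $W_*\colon\C\to[0,\infty)$ be smooth, radial, and convex, equal to $|z|^{p+1}/(p+1)$ for $|z|\leq1$, and affine in $|z|$ for $|z|\geq2$. Choose a smooth function $\Lambda$ which is constant on $|x|\leq R^2$ and satisfies $\Lambda^{p+1}\sim K$ and $|\partial_x^j\Lambda|\lesssim\Lambda(R^2+|x|)^{-j}$. We define
\[
W(x,z)=\chi(x/L)\Lambda(x)^{p+1}W_*\big(z/\Lambda(x)\big),\qquad \Sigma=e^{\varepsilon^2\Delta},\qquad V(u)=\int W(x,\Sigma u(x))\,dx .
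\]
Primes denote derivatives in $z$, and we usually omit the variable $x$. We have
\begin{equation}\label{Wbound}
|\partial_x^j\partial_z^nW|\lesssim K(x)(R^2+|x|)^{-j}\qquad(j\geq0,\ n\geq1).
\end{equation}
Let $\gamma$ be the Gaussian measure with covariance $\jk^{-2}$, and let $\nu=\nu_{R,L}$ be the probability measure proportional to $e^{-V}\gamma$. Formally, $d\nu=e^{-H}du$ with $H=\frac12\|\jk u\|_{L^2}^2+V$. The equation
\begin{equation}\label{truncNLS}
\partial_tu=J(k^2u+\nabla V(u))
\end{equation}
has a localized, smoothing, and globally Lipschitz nonlinearity. It therefore has a global flow, and this flow preserves $\nu$. Until Section \ref{sec:proof}, all expectations are taken with respect to $\nu$.

\subsection{Harmonic analysis}

A \emph{weight} is a function $\varpi>0$ with $|\partial_x^j\log\varpi|\lesssim\ell^{-1}$ for all $j\geq1$. Let $\varrho$ be analytic in the strip $|\Im\xi|\leq\frac12$. With suprema taken over this strip,
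\begin{equation}\label{mult}
\|\varpi\varrho(k)\varpi^{-1}\|_{H^{s+r}\to H^s}\lesssim\sup\la\xi\ra^{-r}|\varrho|,\qquad
\|\varpi\varrho(k)\varpi^{-1}-\varrho(k)\|_{H^s\to H^s}\lesssim\ell^{-1}\sup|\varrho'| .
\end{equation}
Indeed, by a contour shift, the pieces of $\varrho(k)$ and $\varrho'(k)$ between two unit intervals decay exponentially in their distance. On each such pair of intervals, one expands $\varpi(x)/\varpi(y)$ or $(\varpi(x)/\varpi(y)-1)/(x-y)$ in a Fourier series. We use \eqref{mult} without comment to move weights past multipliers. In particular, the Hessian $V''=\Sigma W''(\Sigma u)\Sigma$ commutes with weights up to errors $O(\varepsilon L)$.

A \emph{cut-off} $\pi_I$ is a multiplier whose symbol is a real bump function adapted to an interval $I$, convolved with the unit Gaussian. We also allow multiplication by a real analytic symbol which obeys the same derivative bounds near $I$, such as $\Sigma$. Then \eqref{mult} applies. The tails outside $I$ are Gaussian and will always be negligible, so we speak of $\pi_I$ as being supported in $I$. We write $\pi_\lambda$ and $\pi_{\leq\lambda}$ for the dyadic cut-offs, and
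\[
u_{\leq A}=\pi_{\leq A}\Sigma u,\qquad u_{>A}=\Sigma u-u_{\leq A}.
\]
If $|s|\lambda\lesssim1$, then \eqref{mult} also applies to $S(s)\pi_{\leq\lambda}$. The kernel of this operator has $L^1$-norm $O(1+\lambda|s|^{1/2})$.

\subsection{Probability theory}

Since $V$ is convex, the Brascamp--Lieb and Bakry--\'Emery inequalities \cite{BL76,BGL14} give
\begin{equation}\label{BL}
\operatorname{Var}F\leq\E\|\jk^{-1}\nabla F\|_{L^2_x}^2,\qquad
\E e^{F-\E F}\leq\exp\Big(\tfrac12\sup_u\|\jk^{-1}\nabla F\|_{L^2_x}^2\Big).
\end{equation}
As $V$ is even, linear functionals of $u$ satisfy the same Gaussian tail bounds as under $\gamma$. A union bound over a fine grid then gives the following lemma.

\begin{lemma}[Good event]\label{lem:good}
For every $\lambda\geq1$, there is an event $\Omega_\lambda$ with $\nu(\Omega_\lambda^c)\lesssim e^{-\lambda^\delta}$ on which
\[
|S(s)\pi_q\Sigma u(x)|\leq\lambda^\delta q^{-\frac12+\delta}\qquad\text{for all dyadic }q\geq1,\ |x|\leq\lambda^3,\ |s|\leq1 .
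\]
\end{lemma}

\section{Localization by Langevin dynamics}

\subsection{The calculus}

For a \emph{level} $X\in\R$, we define
\[
w_\pm=e^{(\pm x-X)/\ell},\qquad w=(w_+^2+w_-^2)^{1/2},\qquad c_\pm=w_\pm/w,\qquad D=w\nabla,\qquad D_\pm=w_\pm\nabla .
\]
Here $\nabla$ is the $L^2_x$-gradient with respect to $u$. We write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the inner product and norm of $L^2(\nu)$. We use the same symbols for vector fields, with values in $L^2_x$, and for two-tensors, with values in $L^2_x\otimes_\R L^2_x$. A subscript $1$ or $2$ on a spatial operator indicates the tensor slot on which it acts. Functions of $u$ may be complex-valued, in which case their real and imaginary parts are treated as two components.

Let $D^*$ be the adjoint of $D$. For an operator $a$ on $L^2_x$, which may depend on $u$, we set $\Gamma(a)=D^*aD$. We also set
\[
\cN=D^*D,\qquad \cH=w(\jk^2+V'')w\geq0,\qquad \cN^{(1)}=\cN+\cH,\qquad\cN^{(2)}=\cN+\cH_1+\cH_2 .
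\]
The symbol $P_\tau$ denotes $e^{-\tau\cN}$, $e^{-\tau\cN^{(1)}}$, or $e^{-\tau\cN^{(2)}}$ when it acts on functions, vector fields, or two-tensors, respectively. Roughly speaking, $P_1$ averages over the field in the region $|x|>X$.

Let $d\xi=D\xi-(D\xi)^T$. The commutation relation $[D_i,D_j^*]=\cH_{ij}$ and the symmetry of $D\cH$ give the Bochner--Weitzenb\"ock formulas (see \cite{BGL14,HS94})
\begin{gather}
\la D^*\xi,D^*\xi'\ra=\E\operatorname{tr}(D\xi\,D\xi')+\la\xi,\cH\xi'\ra,\label{bochner}\\
DD^*\xi=D_2^*D_1\xi+\cH\xi=\cN^{(1)}\xi-\tfrac12d^*d\xi,\qquad DP_\tau=P_\tau D,\qquad dP_\tau=P_\tau d.\label{hodge}
\end{gather}
Since $\cH\geq0$, we also have $\|D^2F\|\leq\|\cN F\|$ and the reverse Poincar\'e inequality
\begin{equation}\label{reverse}
\sup_u\|DP_\tau F\|_{L^2_x}\leq\tau^{-1/2}\sup_u|F| .
\end{equation}

\begin{remark}[Regularity]\label{rem:regular}
We call a bounded function \emph{regular} if it is smooth and each of its derivatives is given by a smooth kernel which, together with its spatial derivatives, decays like $e^{-|x|/4}$ in every variable, uniformly in $u$. Every operation below is applied to regular functions and involves only finitely many factors of $w$. This justifies the algebraic manipulations, and it is the purpose of $L$ and $\varepsilon$. Note that $P_\tau$ preserves regularity. Indeed, the Langevin equation has additive noise, $\nabla V$ and its derivatives are bounded with values in smooth functions of Gaussian decay, and $e^{-\tau\jk^2w^2}$ preserves smoothness and exponential decay of rate at most $\frac12$.
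\end{remark}

\subsection{Weighted estimates}

For vector fields, let $\|\xi\|_s=\|(1+\cN^{(1)})^{s/2}\xi\|$, and similarly for functions and two-tensors. Then
\begin{equation}\label{H1}
\|D\xi\|+\|\jk w\xi\|\lesssim\|\xi\|_1,\qquad\|\xi\|_{-1}\leq\|\jk^{-1}w^{-1}\xi\|,\qquad\|D_2^*Y\|_{-1}\leq\|Y\| .
\end{equation}

\begin{lemma}[Weighted smoothing]\label{lem:weighted}
Let $\varpi$ be a weight, and let $\varrho=b\jk^r$ with $0<b\leq1$ and $0\leq r\leq1$. Put $[\xi]_s=\|\varrho\varpi\xi\|_s+\|K\varpi\xi\|_s$. For $0<\tau\leq2$ and $s'\leq s$ in $\{-1,0,1\}$, we have
\begin{equation}\label{weighted}
[P_\tau\xi]_s\lesssim\tau^{-(s-s')/2}[\xi]_{s'} .
\end{equation}
The same holds in either slot of a two-tensor. Furthermore, for $-2\leq r\leq1$ and $a,j\in\R$,
\begin{equation}\label{gain}
\|\jk^{r+1}w^{a+1}K^jP_\tau\xi\|\lesssim\tau^{-1/2}\|\jk^rw^aK^{j+1}\xi\| .
\end{equation}
\end{lemma}

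\begin{proof}
The operators $\varrho$, $\varpi$, and $K$ commute with $\cN$. From \eqref{Wbound}, \eqref{mult}, and $\varrho\leq\jk$, we obtain
\[
\|[\varrho\varpi,\cH]\xi\|_{-1}\lesssim\|K\varpi\xi\|_1,\qquad\|[K\varpi,\cH]\xi\|_{-1}\lesssim\ell^{-1}\|K\varpi\xi\|_1 .
\]
In the first estimate, the products $\varrho V''$ and $V''\varrho$ are bounded separately, so no regularity of $W''(\Sigma u)$ is needed. Consider the Hilbert norm given by $\|\varrho\varpi\xi\|^2+C\|K\varpi\xi\|^2$. If $C$ is large, the form of $1+\cN^{(1)}$ in this Hilbert space is bounded and coercive with respect to $[\,\cdot\,]_1$. Now \eqref{weighted} is the standard estimate for the analytic semigroup of such a form. By \eqref{H1}, the cases $(s',s)=(0,1)$ and $(-1,0)$ give \eqref{gain} for $-1\leq r\leq1$. The remaining range follows by duality.
\end{proof}

The most important instance is the \emph{flux norm}
\[
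\|\xi\|_{\fl,s}=\ell^{-1/2}\|\jk^{1/2}\xi\|_s+\|K\xi\|_s,\qquad\|\xi\|_\fl=\|\xi\|_{\fl,0}.
\]

\subsection{The Liouville operator}

Fix $\omega\in\R$, and let $\cL$ be the generator of the flow of \eqref{truncNLS} minus $i\omega$. This operator is skew-symmetric, and $\omega$ drops out of all commutators. If $\dot\beta$ denotes the derivative of an operator $\beta(u)$ along the flow, the chain rule gives
\begin{equation}\label{lie}
[\cL,\nabla^*\beta\nabla]=\nabla^*\big(\dot\beta-J(k^2+V'')\beta+\beta(k^2+V'')J\big)\nabla .
\end{equation}
Since $kw_\pm=w_\pm(k\pm J/\ell)$, we have
\begin{equation}\label{liefree}
-[Jk^2,w_\pm aw_\pm]=w_\pm\Big(-[J(k^2-\ell^{-2}),a]\pm\tfrac2\ell(ka+ak)\Big)w_\pm .
\end{equation}
For a real symbol $\varrho$, we write $\bar\varrho=\sum_\pm c_\pm\varrho(\pm k)c_\pm$. We also define
\[
g(\xi)=4\xi/\ell,\qquad B=w^{-1}JV''w,\qquad Q=-B-B^T=V''J-JV''+O(\varepsilon L).
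\]
Then
\begin{equation}\label{comm}
[\cL,\cN]=\Gamma(\bar g+Q),\qquad[\cL,\Gamma(\bar\varrho)]=\Gamma\big(\overline{\varrho g}+\bar\varrho Q+[\bar\varrho,B]\big),
\end{equation}
and therefore
\begin{equation}\label{duhamel}
[\cL,P_\sigma]=-\int_0^\sigma P_{\sigma-s}\Gamma(\bar g+Q)P_s\,ds,\qquad|\la\xi,(\bar g+Q)\xi'\ra|\lesssim\|\xi\|_\fl\|\xi'\|_\fl .
\end{equation}
Thus the localization error is measured by the square of a flux norm. Our main estimate shows that it is smaller than $R^{-1/2}$.

\begin{proposition}[Flux estimate]\label{prop:flux}
Let $\psi$ be regular, $|\psi|\leq1$, and $\|\cL\psi\|\lesssim R^{-1}$. Then there is a level $X\in[R,2R]$ such that, for all $0<\sigma\leq1$,
\begin{align}
\|DP_\sigma\psi\|_\fl&\lesssim\sigma^{-3/5}R^{-\frac14-\frac\kappa2},\label{flux1}\\
\ell^{-1/2}\big\|\jk^{1/2}\mathbf 1_{|k|\geq R}DP_\sigma\psi\big\|&\lesssim\sigma^{-3/5}R^{-0.3}.\label{flux2}
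\end{align}
\end{proposition}

The proof occupies the next two sections.

\section{The virial identity}

\subsection{Setting}

Fix $\psi$ as in Proposition \ref{prop:flux} and $N_0\in[R^{0.49},R]$. For $X\geq R$, we define
\[
N=N(X)=N_0+R^{-0.6}X,\qquad n(\xi)=\frac{\xi}{\sqrt{N^2+\xi^2}},\qquad m=n^{101},\qquad\cA=\Gamma(\bar m).
\]
Note that $X\leq N^{2.5}$ and $\ell\leq N^{0.92}$. The symbol $m$ is odd and increasing, and $|m(\xi)|\lesssim N^{-2}$ for $|\xi|\lesssim N^{0.98}$. We write $a\lap b$ for $a\lesssim N^{C\delta}b$. When a frequency $\lambda\geq N^{0.98}$ is present, we allow a factor $\lambda^{C\delta}$ instead. Let
\[
f_\sigma=P_\sigma\psi,\qquad z_\sigma=Df_\sigma,\qquad Z_\sigma=D^2f_\sigma .
\]
We omit the subscript when $\sigma=1$, and we put $z_\pm=D_\pm f$ and $Z_{ss'}=D_sD_{s'}f$ for signs $s,s'$. At the level $X_\sigma=X+\frac\ell2\log(1/\sigma)$, the objects $f,z,Z$ become $f_\sigma,\sigma^{1/2}z_\sigma,\sigma Z_\sigma$.

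The two nonnegative terms in the virial identity are
\[
\sJ=\la z,\overline{mg}\,z\ra,\qquad
\sG=\frac12\sum_{s,s'=\pm}\Big\la Z_{ss'},\big(m(sk_1)-m(s'k_2)\big)\big(g(sk_1)-g(s'k_2)\big)Z_{ss'}\Big\ra .
\]
In the picture from the introduction, $\sJ$ is the flux of fast particles through the level $X$, and $\sG$ accounts for one particle overtaking another. Since $m'\lesssim N^{-1}$,
\begin{equation}\label{impurity}
\sI:=\|d(\bar mz)\|=\|(\bar m_1-\bar m_2)Z\|\lesssim(\ell\sG/N)^{1/2}.
\end{equation}
We further define
\begin{gather*}
\sB=\int_0^1\la z_{2-\sigma},\bar mQz_\sigma\ra\,d\sigma,\qquad
\sS=\sup_{X\geq R}(\sJ+\sB)_+,\qquad
\sG^*=\int_{N^{-10}}^1\frac{\sG(X_\sigma)\,d\sigma}{\sigma\sqrt{1-\sigma}},\\
\sM_0=\int_0^1\sigma\|z_\sigma\|^2d\sigma,\qquad
\sM=N^{-2}+\int_{N^{-30}}^{N^{30}}\|z_\sigma\|^2d\sigma,\qquad
\sF=R^{-2}+\sS+\frac N\ell\sM .
\end{gather*}
Since $\psi$ is regular, Lemma \ref{lem:weighted} shows that $\sJ$, $\sB$, and $\sG$ decay exponentially as $X\to\infty$. In particular, $\sS<\infty$. From $\int_0^\infty\|z_\sigma\|^2d\sigma\leq\frac12$, we obtain for $\alpha>\delta$ that
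\begin{equation}\label{sum}
\int_R^\infty\sM_0\frac{dX}\ell\lesssim1,\qquad\int_R^\infty N^{-\alpha}\sM\frac{dX}\ell\lesssim N_0^{-\alpha+\delta},\qquad\int_R^{2R}\sM\frac{dX}\ell\lesssim\log R .
\end{equation}

For all fixed $j$ and $C$, we have $K^j\lap1+N^{-C}w$. Hence, by Lemma \ref{lem:weighted}, an operator $P_\tau$ with $\tau\geq N^{-30}$ absorbs any power of $K$ at the cost of $N^{C\delta}$. Since $\|z_\sigma\|$ is decreasing in $\sigma$, it follows for $N^{-10}\leq\sigma\leq2$ and integers $0\leq b\leq a\leq2$ that
\begin{equation}\label{basic}
\|\jk^bw^aK^jz_\sigma\|\lap\sigma^{-\frac{a+1}2}\sM^{1/2},\qquad\|K^jz_\sigma\|_1\lap\sigma^{-1}\sM^{1/2}.
\end{equation}
The same bounds hold for $D\cN f_\sigma$ if $1\leq\sigma\leq2$. Next, we have $|\xi|\lesssim N+\xi m(\xi)$, $\sJ\leq\sS+|\sB|$, and $|\sB|\lap(\int_0^1\|z_\sigma\|d\sigma)^2$. Using these facts at the level $X_\sigma$, we find that
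\begin{equation}\label{fluxS}
\sigma\|z_\sigma\|_\fl^2\lap\sF\quad(N^{-20}\leq\sigma\leq1),\qquad\sigma\|z_\sigma\|_\fl^2\lesssim\sS+N(X_\sigma)\quad(0<\sigma\leq1).
\end{equation}

\begin{definition}[Acceptable errors]\label{def:acc}
A quantity is \emph{acceptable} if its absolute value is bounded by a constant times
\[
N^{-0.001}(\sG+\sG^*)+R^{-0.6}\sM_0+\big(N^{-1-\theta/5}+\ell N^{-1.95}+R^{-0.6}N^{-0.01}\big)\sM+N^{-1.39}(\sS+R^{-2}).
\]
\end{definition}

By Young's inequality and \eqref{impurity}, each of the following is acceptable, even after multiplication by $N^{C\delta}$:
\begin{equation}\label{list}
N^{-4},\quad N^{-1.4}\sF,\quad N^{-0.4}\ell^{-1}\sM,\quad N^{-0.979}(\ell\sG\sM)^{1/2},\quad(N^{-0.48}+\ell^{-1})\,\sI\,\sM^{1/2}.
\end{equation}

\subsection{The identity}

In integrals over $\sigma\in[0,1]$, we always write $\tau=1-\sigma$. We define
\[
y_\tau=DP_\tau\cA f-\bar mD\cN f_{1+\tau},\qquad\sC=\la z,\cH\overline{mg}\,z\ra-\la\bar mz,\cH\bar gz\ra .
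\]

\begin{lemma}[Virial identity]\label{lem:virial}
Let $\partial_X$ denote the derivative in $X$ at fixed $N$. Then
\begin{equation}\label{virial}
\begin{aligned}
-\frac\ell2\partial_X(\sJ+\sB)+2\sG={}&-2\la DP_1\cL\psi,\bar mz\ra-2\sC+2\int_0^1\sigma\la DP_\tau\cA f,[\bar g,\cH]z_\sigma\ra\,d\sigma\\
&+2\int_0^1\la y_\tau,Qz_\sigma\ra\,d\sigma-\la z,[\bar m,B]z\ra .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
We compute $\la\psi,[\cL,P_1\cA P_1]\psi\ra$ in two ways. By \eqref{comm} and \eqref{duhamel},
\begin{equation}\label{v1}
-2\la DP_1\cL\psi,\bar mz\ra=\sJ+\la z,(\bar mQ+[\bar m,B])z\ra-2\int_0^1\la P_\tau\cA f,\Gamma(\bar g+Q)f_\sigma\ra\,d\sigma .
\end{equation}
Since $[\Gamma(\bar g),\cN]=\Gamma([\bar g,\cH])$, an integration by parts in $\sigma$ gives
\[
\int_0^1P_\tau\Gamma(\bar g)P_\sigma\,d\sigma=\Gamma(\bar g)P_1+\int_0^1\sigma P_\tau\Gamma([\bar g,\cH])P_\sigma\,d\sigma .
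\]
At the level $X_t$ and for fixed $N$, we have $\sJ=t\la z_t,\overline{mg}z_t\ra$ and $\sB=\int_0^t\la z_{2t-\sigma},\bar mQz_\sigma\ra d\sigma$. Differentiating at $t=1$ yields
\begin{align*}
-\tfrac\ell2\partial_X\sJ&=\sJ-2\la\cN f,\Gamma(\overline{mg})f\ra,\\
-\tfrac\ell2\partial_X\sB&=\la z,\bar mQz\ra-2\int_0^1\la\bar mD\cN f_{1+\tau},Qz_\sigma\ra\,d\sigma .
\end{align*}
Finally, \eqref{bochner}, the symmetry of $Z$, and $c_+^2+c_-^2=1$ give
\[
\la\cN f,\Gamma(\overline{mg})f\ra-\la\cA f,\Gamma(\bar g)f\ra=\la Z,(\overline{mg}_1-\bar m_1\bar g_2)Z\ra+\sC=\sG+\sC .
\]
Inserting these identities into \eqref{v1} proves \eqref{virial}.
\end{proof}

\subsection{The curvature terms}

By \eqref{hodge}, we can write $y_\tau=y_\tau'+y_\tau''$, where
\begin{equation}\label{ysplit}
y'_\tau=-\tfrac12d^*P_\tau d(\bar mz),\qquad
y''_\tau=P_\tau[\cH,\bar m]z-\int_0^\tau P_s[\cH,\bar m]D\cN f_{1+\tau-s}\,ds .
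\end{equation}

\begin{lemma}\label{lem:y}
We have $\|y_\tau\|+\tau^{1/2}\|y_\tau\|_1\lap1$ and $\|y'_\tau\|+\tau^{1/2}\|y'_\tau\|_1\lesssim\tau^{-1/2}\sI$. Furthermore,
\[
\int_0^1\sigma^{-1/2}\|y''_\tau\|\,d\sigma\lap(N\ell)^{-1}\sM^{1/2},\qquad\int_0^1\|y''_\tau\|_1\,d\sigma\lap(N\ell)^{-1/2}\sM^{1/2}.
\]
\end{lemma}

\begin{proof}
For the first bound, it suffices to show that $D\cA f=\cA z+\cH\bar mz$ has norm $\lap1$. We apply \eqref{bochner} to each component of $z$ and use the symmetry of $Z$. This gives
\[
\|\cA z\|\lesssim\|\cN z\|+\|D(\jk Kwz)\|\leq\|\cN^{(1)}z\|+\|\cH z\|+\|\jk Kwz\|_1\lap1 .
\]
The term $\cH\bar mz$ is bounded by \eqref{basic}. The estimate for $y'_\tau$ follows from \eqref{H1}.

Now let $\xi$ be $z$ or $D\cN f_t$ with $1\leq t\leq2$. In $[w\jk^2w,\bar m]$, either $w$ is commuted with $m$ or $\jk^2$ is commuted with $c_\pm$. Since $|m'|\lesssim N^{-1}$ and $|m|\lesssim\min(\jk/N,\jk^2/N^2)$, we obtain from \eqref{basic} that
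\[
\|[w\jk^2w,\bar m]\xi\|+\|wV''w\bar m\xi\|\lap(N\ell)^{-1}\sM^{1/2}.
\]
The remaining term $\bar mwV''w\xi$ has norm $\lap\sM^{1/2}$. Two applications of \eqref{gain} also give
\[
\|P_s\bar mwV''w\xi\|\lesssim s^{-1}\|\jk^{-2}w^{-2}K^2\bar mwV''w\xi\|\lap s^{-1}N^{-2}\sM^{1/2}.
\]
Hence $\|P_s[\cH,\bar m]\xi\|_j\lap s^{-j/2}\min(1,(sN\ell)^{-1})\sM^{1/2}$ for $j=0,1$. Integration gives the bounds on $y''_\tau$.
\end{proof}

By the first bound in Lemma \ref{lem:y} and $\|z_\sigma\|+\sigma^{1/2}\|z_\sigma\|_1\lesssim\sigma^{-1/2}$, the ranges $\sigma<N^{-10}$ and $\tau<N^{-10}$ contribute $O(N^{-4})$ to the integrals involving $y_\tau$ below. We discard them from now on.

\begin{lemma}\label{lem:linear}
The negative part of $\sC$ and the first integral in \eqref{virial} are acceptable.
\end{lemma}

\begin{proof}
By \eqref{basic} and $|m|\lesssim\jk/N$, the contribution of $V''$ to $\sC$ is bounded by
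\[
\|Kz\|\|w^2\overline{mg}z\|+\|w\bar mz\|\|Kw\bar gz\|\lap(N\ell)^{-1}\sM .
\]
The contribution of $\jk^2$ is a sum over two signs $s,s'$. Each summand is the quadratic form of a multiplier, evaluated at $w_sw_{s'}\nabla f$. Its symbol is
\[
\Re\big[(1+\xi_1^2)\,g(\xi_2)\big(m(\xi_2)-ss'm(\xi_3)\big)\big],\qquad\xi_j=\xi+O(\ell^{-1}).
\]
Since $|\xi m'(\xi)|\lesssim1$, this equals $(1-ss')\la\xi\ra^2g(\xi)m(\xi)+O(\ell^{-2}\la\xi\ra^2)$. The main term is nonnegative. The error contributes $O(\ell^{-2}\|\jk wz\|^2)=O(\ell^{-2}\sM_0)$.

The commutator $[\bar g,w\jk^2w]$ is a second-order operator with coefficients $O(\ell^{-2}w^2)$. Hence
\[
|\la\xi,[\bar g,\cH]\xi'\ra|\lesssim\ell^{-2}\|\jk w\xi\|\|\jk w\xi'\|+\ell^{-1}\|\jk w^2\xi\|\|K\xi'\|+\ell^{-1}\|w\xi\|\|K\xi'\|_1 .
\]
For $\xi=\bar mD\cN f_{1+\tau}$ and $\xi'=z_\sigma$, the first term contributes $O(\ell^{-2}\sM_0)$ to the integral. The other two contribute $\lap(N\ell)^{-1}\sM+N^{-5}$. For $\xi=y_\tau$, we use instead that the left-hand side is $\lesssim\ell^{-1}\|\xi\|_1\|K\xi'\|_1$. By Lemma \ref{lem:y}, the contribution is $\lap\ell^{-1}\sI\sM^{1/2}+\ell^{-1}(N\ell)^{-1/2}\sM$, which is covered by \eqref{list}.
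\end{proof}

\section{Estimates of the nonlinear terms}

In this section, we show that the last two terms in \eqref{virial} are acceptable. In both, we may replace $B$ by $JV''$. By \eqref{basic}, we may also multiply $W''$ by $\chi(w/N^{10})$, and we absorb this factor into $W$. All coefficients are then supported in $\{w\leq2N^{10}\}\subseteq\{|x|\leq2X\}$, where $K\lap1$.

Throughout, $\lambda\geq N^{0.98}$ is dyadic, and
\[
h=\lambda^{-1.45},\qquad M=\lambda^{1+\theta}.
\]
We call a term \emph{negligible} if it is $O(\lambda^{-C})$ for every $C$. If an operator with polynomially bounded moments is applied to $z_\sigma$, then the contribution of $\Omega_\lambda^c$ is negligible, by Lemma \ref{lem:good} and \eqref{reverse}. In this situation, we may work on $\Omega_\lambda$. Whenever an operator is applied to $Z$, we use bounds that hold for every $u$.

\subsection{Normal forms}

Fix $\eta\in C_c^\infty((0,1))$ with $\eta\geq0$ and $\int\eta=1$, and put $\eta_h(s)=h^{-1}\eta(s/h)$. For an operator $b(u)$, we define
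\[
b_s(u)=S(-s)\,b(S(s)u)\,S(s),\qquad b^{\mathrm{av}}=\int\eta_h(s)\,b_s\,ds .
\]

\begin{lemma}\label{lem:coeff}
Let $\phi$ be a $z$-derivative of $W$ of order at least two, and let $\lambda^{0.4}\leq A\leq\lambda^2$. The following holds on $\Omega_\lambda$.
\begin{enumerate}[label=(\roman*)]
\item On the support of $\phi$, we have $|S(s)u_{>A}|\lap A^{-1/2}$ for $|s|\leq1$.
\item If $q\leq A\lambda^{-\theta/10}$, then $\|\pi_{\leq q}(\phi(\Sigma u)-\phi(u_{\leq A}))\|_{L^\infty}\lap A^{-1}$.
\item Consider the space-time integral of $\eta_h(s)\phi(S(s)u_{\leq A})$ against a product of free waves and conjugates of free waves with frequencies $\xi_j=O(\lambda^2)$. Up to negligible errors, only frequencies with
\[
\Big|\sum\pm\xi_j\Big|\leq\lambda^\delta A,\qquad\Big|\sum\pm\xi_j^2\Big|\leq\lambda^\delta(A^2+h^{-1})
\]
contribute. The signs record the conjugations and are the same in both sums.
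\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from Lemma \ref{lem:good}. That lemma and \eqref{Wbound} also give
\[
|\partial_x^i\partial_s^j\phi(S(s)u_{\leq A})|\lesssim_{i,j}KA^{i+2j},
\]
which implies (iii) by integration by parts. For (ii), Taylor's formula and (i) show that the difference equals $\phi'(u_{\leq A\lambda^{-\delta}})u_{>A}$ up to an error $\lap A^{-1}$. By the same derivative bounds, this product is negligible at frequencies $\leq q$.
\end{proof}

\begin{definition}[Blocks]\label{def:block}
A \emph{block} is an operator $b(u)=\pi_I\Phi(u)\pi_{I'}$ with the following properties. The frequencies in $I$ and $I'$ have size between $\lambda^{0.49}$ and $\lambda$, up to constants. The matrix-valued function $\Phi(u)$ is a smooth pointwise function of $x$ and at most three fields $u_{\leq A}$ with $A\leq M$, supported in $\{w\leq2N^{10}\}$, and possibly followed by a dyadic cut-off. It is $\lap1$, as are its first derivatives with respect to these fields. Unless all frequencies in $I\cup I'$ are $\gtrsim\lambda^{1-\theta}$, we also require that $|\Phi|\lap\lambda^{-1/2+\theta}$. All bounds hold for every $u$.
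\end{definition}

\begin{lemma}[Normal form]\label{lem:NF}
Let $\sigma,\tau\in[N^{-10},1]$. Let each of $F,F'$ be one of the functions $f_\sigma$, $P_\tau\cA f$, or $\cN f_{1+\tau}$, and put $t_F=\sigma$, $\tau$, or $1$, respectively. Let $b$ be a block, let $\zeta$ be a measure on $[0,h]$ of mass $O(h)$, and let $a=\int b_s\,\zeta(ds)$. Then $a':=\partial_sa_s|_{s=0}$ satisfies
\begin{equation}\label{NF}
|\la D_\pm F,a'D_\pm F'\ra|\lap(t_Ft_{F'})^{-1}\lambda^{-0.01}\big(N^{-1.1}\sM+N^{-1.4}\sF\big).
\end{equation}
In particular, \eqref{NF} holds with $a'$ replaced by $b^{\mathrm{av}}-b$.
\end{lemma}

\begin{proof}
The last statement corresponds to $\zeta(ds)=(\int_s^\infty\eta_h)\,ds$. We prove \eqref{NF} in three steps.

\emph{Step 1: The functions $F$ vary slowly in time.} We claim that
\begin{gather}
\|DF\|_1\lap t_F^{-1}\sM^{1/2},\qquad\|DF\|_{\fl,1}\lap t_F^{-1}\sF^{1/2},\label{A1}\\
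|\la\cL F,G\ra|\lap t_F^{-1}\sF^{1/2}\big(\|DG\|_{\fl,-1}+\|G\|_{-1}\big).\label{A2}
\end{gather}
For $F=f_\sigma$, \eqref{A1} follows from \eqref{basic}, \eqref{fluxS}, and Lemma \ref{lem:weighted}. Moreover, \eqref{duhamel} gives
\[
|\la\cL f_\sigma,G\ra|\lesssim\sigma^{-1/2}\|\cL\psi\|\|G\|_{-1}+\int_0^\sigma(\sigma-s)^{-1/2}\|z_s\|_\fl\,ds\ \|DG\|_{\fl,-1},
\]
and \eqref{A2} follows from \eqref{fluxS}. For any operator $e(u)$, \eqref{hodge} gives
\begin{equation}\label{DGamma}
D\Gamma(e)G=D_2^*\big(e_2D^2G+(D_1e)DG\big)+\cH eDG .
\end{equation}
In particular, $\|D\cA G\|_{\fl,-1}\lesssim\|KDG\|_{\fl,1}$. Together with $\|\cA f\|\lap\sM^{1/2}$ and Lemma \ref{lem:weighted}, this gives \eqref{A1} for $F=P_\tau\cA f$. It also gives $\|DP_s\cA f\|_\fl\lap s^{-1/2}\sF^{1/2}$ for $0<s\leq1$. We now write
\[
\la\cL F,G\ra=\la[\cL,P_\tau]\cA f,G\ra+\la[\cL,\cA]f,P_\tau G\ra+\la\cL f,\cA P_\tau G\ra .
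\]
The first term is estimated by \eqref{duhamel}, the second by \eqref{comm}, and the third by \eqref{A2} for $f$. The function $\cN f_{1+\tau}=P_{1/2+\tau}\Gamma(1)f_{1/2}$ is treated in the same way.

\emph{Step 2: The corrector is small.} Let $e$ be $c_\pm ac_\pm$ or its transpose. We estimate the three terms in \eqref{DGamma}, with $G=F$, in the norm $\|\cdot\|_{\fl,-1}$.

The first term is $\lap h\|DF\|_{\fl,1}$. In the second, the derivative $D_1$ only sees frequencies $\lesssim M$. Thus the flux weight costs $(M/\ell)^{1/2}$, and the Hilbert--Schmidt norm in the first slot costs $M^{1/2}$. The factor $w$ in $D_1$ is moved onto $DF$, whose relevant frequencies are $\gtrsim\lambda^{0.49}$. By \eqref{H1}, the second term is
\[
\lap\ell^{-1/2}hM\lambda^{-0.49}\|DF\|_1=\ell^{-1/2}\lambda^{-0.94+\theta}\|DF\|_1 .
\]
The third term is $\lap\ell^{-1/2}\lambda^{3/2}\|weDF\|$. By the last condition in Definition \ref{def:block}, it satisfies the same bound as the second. Since $\ell^{-1}\sM\leq N^{-1}\sF$ and $\lambda\geq N^{0.98}$, we conclude that
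\begin{equation}\label{small}
\|D\Gamma(e)F\|_{\fl,-1}+\|\Gamma(e)F\|_{-1}\lap t_F^{-1}\lambda^{-0.01}N^{-1.4}\sF^{1/2}.
\end{equation}

\emph{Step 3: Conclusion.} By \eqref{A2} and \eqref{small}, the quantity $\la F,[\cL,\Gamma(c_\pm ac_\pm)]F'\ra$ satisfies the bound in \eqref{NF}. By \eqref{lie} and \eqref{liefree}, it equals $\la D_\pm F,(a'+r)D_\pm F'\ra$. The remainder $r$ consists of the derivative of $a$ in the direction $J\nabla V$, products of $a$ with $V''$ or $\ell^{-2}J$, and $\pm2\ell^{-1}(ka+ak)$. Since $|S(s)\pi_{\leq M}\nabla V|\lap1+Mh^{1/2}$ on the support of $\Phi$, the operator norm of $r$ is
\[
\lap Mh^{3/2}+\ell^{-1}\lambda h=\lambda^{-1.175+\theta}+\ell^{-1}\lambda^{-0.45}.
\]
Together with \eqref{A1}, this proves \eqref{NF}.
\end{proof}

For each $\lambda$, we use Lemma \ref{lem:NF} for at most $\lambda^{C\theta}$ blocks. The total error is therefore acceptable.

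\subsection{The stretching term}

\begin{proposition}\label{prop:Q}
The term $\int_0^1\la y_\tau,Qz_\sigma\ra\,d\sigma$ is acceptable.
\end{proposition}

\begin{proof}
Let $\pi=\pi_{\leq N^{0.98}}$, and write $Q=\pi Q\pi+\sum_\lambda(\pi_\lambda Q\pi_{\leq\lambda}+\pi_{<\lambda}Q\pi_\lambda)$.

\emph{Case 1: High frequencies.} In the summand with index $\lambda$, we replace $\Sigma u$ by $u_{\leq A}$, where $A=\lambda^{1-\theta}$. By Lemma \ref{lem:coeff}(i) and Lemma \ref{lem:y}, the total error is $\lap N^{-0.48}\sI\sM^{1/2}+(N\ell)^{-1}\sM$. Up to negligible terms, both frequencies are now $\sim\lambda$, so that we are left with $O(1)$ blocks $b$. Up to commutators $[b,c_\pm]$, which have norm $\lap(\lambda\ell)^{-1}$,
\[
\la y_\tau,bz_\sigma\ra=\sum_\pm\Big(\la D_\pm P_\tau\cA f,bD_\pm f_\sigma\ra\mp\la D_\pm\cN f_{1+\tau},mbD_\pm f_\sigma\ra\Big).
\]
By Lemma \ref{lem:NF}, we may replace $b$ by $b^{\mathrm{av}}$. The matrix $W''J-JW''$ is anti-linear over $\C$. Hence the time frequency in Lemma \ref{lem:coeff}(iii) is $\xi_1^2+\xi_2^2\sim\lambda^2$, and $b^{\mathrm{av}}$ is negligible.

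\emph{Case 2: Low frequencies.} The contribution of $y''_\tau$ is $\lap(N\ell)^{-1}\sM$. Up to a sign, the contribution of $y'_\tau$ to the integrand is
\[
\la(\bar m_1-\bar m_2)Z,P_\tau Y\ra,\qquad Y=D_2(\pi Q\pi z_\sigma)=(\pi Q\pi)_1Z_\sigma+Y'.
\]
Here $Y'$ contains the derivative of $Q$. Because of the cut-off $\pi$ in the first slot, we have
\[
\|w_2^{-1}Y'\|\lap N^{0.49}\|z_\sigma\|,\qquad\|(K_1+K_2)Y\|\lap\sigma^{-1}N^{0.49}\sM^{1/2}.
\]
Let $\tilde\pi$ be a fattened version of $\pi$, and let $e$ be $1-\tilde\pi$ or $n^{50}c_\pm$. Both symbols $1-\tilde\pi$ and $n^{50}$ are $O(N^{-0.98}\la\xi\ra)$. Hence $\|[\cH,e]\xi\|_{-1}\lesssim N^{-0.98}\|K\xi\|_1$. By Duhamel's formula and Lemma \ref{lem:weighted},
\[
\|[P_\tau,e_j]Y\|\lesssim N^{-0.98}\|K_jY\|\qquad(j=1,2).
\]
We insert $\tilde\pi_1$ in front of $Y$ and move it to the left factor. This costs $\sigma^{-1}N^{-0.49}\sI\sM^{1/2}$, up to $N^{C\delta}$, and $\tilde\pi\bar m=O(N^{-2})$ removes the term $\bar m_1$. In $\bar m_2$, we write $m=n^{51}n^{50}$ and move $(n^{50}c_\pm)_2$ to the right of $P_\tau$.

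For $|\xi_1|\lesssim N^{0.98}\ll|\xi_2|$, the symbol in $\sG$ is $\gtrsim\ell^{-1}N^{0.98}n(\xi_2)^{100}$. Therefore
\[
\|\tilde\pi_1(n^{50}c_\pm)_2Z\|^2\lesssim\ell N^{-0.98}\sG+N^{-1.9}\sM .
\]
The same bound holds for $\sigma Z_\sigma$, with $\sG(X_\sigma)$ in place of $\sG$. By \eqref{H1}, we also have $\|(n^{50}c_\pm)_2Y'\|_{-1}\lesssim N^{-1}\|w_2^{-1}Y'\|$. The remaining terms, including the second commutator, are thus
\[
\lap\frac1{\sigma\sqrt\tau}\big(\ell N^{-0.98}\sG+N^{-1.9}\sM\big)^{1/2}\big(\ell N^{-0.98}\sG(X_\sigma)+N^{-0.98}\sM\big)^{1/2}.
\]
Since $\ell\leq N^{0.92}$, the integral of this expression is acceptable.
\end{proof}

\subsection{The force term}\label{sec:force}

We first record a way of using $\sG$ to control the interaction of separated frequencies. Fix a sign $\pm$. For intervals $I$ and $I'$, let $Z_{II'}$ be the restriction of $Z_{\pm\pm}$ to frequencies in a slight enlargement of $I\times I'$.

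\begin{lemma}\label{lem:skorokhod}
Let $e(u)$ be $\pi_I\Phi(u)\pi_{I'}$ or its time average, where $\Phi$ is as in Definition \ref{def:block} and $I'\subseteq\{|\xi|\lesssim\lambda'\}$ with $\lambda'\geq\lambda^{0.49}$. Let $\|e\|_\infty$ be the supremum of its operator norm, and let $\tilde\pi_{I'}$ be a fattened cut-off. Then, up to negligible terms,
\[
|\la z_\pm,ez_\pm\ra|\lesssim\sM^{1/2}\Big(\|e\|_\infty\|Z_{II'}\|+\|(\tilde\pi_{I'}D_\pm e^T)z_\pm\|+\lambda'\|w_\pm e^Tz_\pm\|\Big)+N^{-5}\|e\|_\infty .
\]
In the middle term, $\tilde\pi_{I'}$ acts on the direction of differentiation.
\end{lemma}

\begin{proof}
Let $F=f-f_{N^{10}}$ and $\xi=e^Tz_\pm$. Then $\|z-DF\|\leq N^{-5}$ and $\|F\|^2\leq\|f\|^2-\|f_{N^{10}}\|^2\leq2\sM$. It therefore suffices to bound $\|D_\pm^*\xi\|$, and we use \eqref{bochner}. Since $\xi$ has frequencies in $I'$, only derivatives in directions with frequencies in $I'$ contribute to $\operatorname{tr}(D_\pm\xi)^2$. This gives the first two terms. The term involving $\cH$ gives the third.
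\end{proof}

\begin{proposition}\label{prop:force}
The term $\la z,[\bar m,B]z\ra$ is acceptable.
\end{proposition}

\begin{proof}
Up to $O(\varepsilon L\|z\|^2)$, this term equals $\sum_\pm\pm\la z_\pm,[m,JV'']z_\pm\ra$. We fix the sign and absorb the outer factors $\Sigma$ into the cut-offs. The part in which both frequencies are at most $N^{0.98}$ is $\lap N^{-2}\sM$.

Now let the larger frequency be $\sim\lambda\geq N^{0.98}$, and put $\alpha_\lambda=\min(1,\lambda/N)^2$. Then $|m|\lesssim\alpha_\lambda$ for $|\xi|\lesssim\lambda$, and $|m^{(j)}|\lesssim\alpha_\lambda\lambda^{-j}$ for $|\xi|\sim\lambda$. Errors which are
\begin{equation}\label{target}
\lap\alpha_\lambda\lambda^{-1-\theta/4}\sM
\end{equation}
have an acceptable sum. By Lemma \ref{lem:coeff}(ii), we may thus replace $W''(\Sigma u)$ by $W''(u_{\leq M})$. We then decompose the two frequencies, symmetrically, into pairs of intervals $I,I'$ of three kinds:
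\begin{enumerate}[label=(\alph*)]
\item $I$ is a dyadic interval at distance $\sim\lambda$ from the origin. The interval $I'$ is either dyadic at distance $\lambda'\in[\lambda^{0.49},\lambda^{1-\theta}]$, or it is $\{|\xi|\lesssim\lambda'\}$ with $\lambda'=\lambda^{0.49}$.
\item $I$ and $I'$ have length $\lambda^{1-2\theta}$, lie in $\{\lambda^{1-\theta}\lesssim|\xi|\lesssim\lambda\}$, and have distance at least $100\lambda^{1-2\theta}$.
\item As in (b), but with distance less than $100\lambda^{1-2\theta}$.
\end{enumerate}

In (a) and (b), let $m_+$ and $m_-$ be the supremum and infimum of $|m(\xi)-m(\xi')|$ over the enlarged rectangle $I\times I'$. From the formula for $m$, we have $m_+\lesssim\alpha_\lambda$ and $m_+^2/m_-\lesssim1+\lambda^{0.98}N^{-2}$. From the definition of $\sG$,
\begin{equation}\label{ZII}
m_+\|Z_{II'}\|\lesssim\big(1+\lambda^{0.49}N^{-1}\big)\big(\ell\sG/\operatorname{dist}(I,I')\big)^{1/2}.
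\end{equation}
After subtracting a constant from $m$, we can absorb $m/m_+$ into the cut-offs. We claim that, up to the errors from Lemma \ref{lem:NF} and terms with sum $O(N^{-4})$,
\begin{equation}\label{claim}
|\la\pi_Iz_\pm,JW''(u_{\leq M})\pi_{I'}z_\pm\ra|\lap
\begin{cases}
\lambda^{-1-\theta/3}\sM+\lambda^{-1/2+\theta}\|Z_{II'}\|\sM^{1/2}&\text{in (a)},\\
\lambda^{-1.04}\sM+\lambda^{-0.9}\|Z_{II'}\|\sM^{1/2}&\text{in (b)}.
\end{cases}
\end{equation}
The position of $J$ plays no role in (a), so the transposed pairs are covered as well. There are $O(\log\lambda)$ pairs in (a) and $O(\lambda^{4\theta})$ pairs in (b). By \eqref{target}, \eqref{ZII}, and \eqref{list}, the claim shows that their total contribution is acceptable.

Given $A<M$, we write $v=u_{\leq M}-u_{\leq A}$. We let $\tilde v$ be a smooth pointwise truncation of $v$, with Lipschitz constant $O(1)$, at a height $\lap A^{-1/2}$. By Lemma \ref{lem:coeff}(i), the height can be chosen so that the truncation is inactive on $\Omega_\lambda$, also along the linear flow.

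\medskip
\emph{Case (a).} Let $A=\lambda^{1-\theta/10}$ and $A'=\lambda'\lambda^{-\theta/10}$. We define $\Phi$ by
\[
W''(u_{\leq A}+\tilde v)=W''(u_{\leq A})+W'''(u_{\leq A'})\tilde v+\Phi .
\]
If $I'$ contains the origin, we omit the middle term.

The first term is negligible, since $A\ll\operatorname{dist}(I,I')$. The middle term defines a block, so we may replace it by its time average. This involves three free waves with frequencies $\xi_1\in I$, $\xi_2\in I'$, and $\xi_3$. If $\sum\pm\xi_j=0$, then $|\sum\pm\xi_j^2|$ is at least one of $2|\xi_1\xi_2|$, $2|\xi_1(\xi_1-\xi_2)|$, and $2|\xi_2(\xi_1-\xi_2)|$. Thus
\begin{equation}\label{three}
\Big|\sum\pm\xi_j^2\Big|\geq c\min(|\xi_1|,|\xi_2|)\operatorname{dist}(I,I')-C\lambda\Big|\sum\pm\xi_j\Big| .
\end{equation}
Since $\lambda\lambda'\geq\lambda^{1.49}$, Lemma \ref{lem:coeff}(iii) shows that the average is negligible.

To the last term we apply Lemma \ref{lem:skorokhod}. For every $u$, we have $|\Phi|\lap A^{-1/2}$. The field $\tilde v$ does not depend on the frequencies in $I'$. Hence the derivative of $\Phi$ in these directions also has a coefficient $\lap A^{-1/2}$. Since $\|w\pi_Iz_\pm\|\lesssim\lambda^{-1}\sM^{1/2}$, the middle term in Lemma \ref{lem:skorokhod} contributes
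\[
\lap(\lambda')^{1/2}A^{-1/2}\lambda^{-1}\sM\leq\lambda^{-1-\theta/3}\sM .
\]
If $I'$ is dyadic, then $|\Phi|\lap(AA')^{-1/2}$ on $\Omega_\lambda$, and the third term contributes
\[
\lap\lambda'(AA')^{-1/2}\lambda^{-1}\sM=\lambda^{-1+\theta/10}(\lambda'/\lambda)^{1/2}\sM\leq\lambda^{-1-\theta/3}\sM .
\]
If $I'$ contains the origin, it contributes $\lap\lambda^{0.49}A^{-1/2}\lambda^{-1}\sM$, which is smaller. This proves \eqref{claim} in case (a).

\medskip
\emph{Case (b).} The whole operator is a block, and we replace it by its time average. Let $A=\lambda^{1-10\theta}$, and expand $W''(u_{\leq A}+v)$ to second order in $v$. The remainder is $\lap A^{-3/2}$. By Lemma \ref{lem:coeff}(iii), the term of order zero is negligible, since $|\xi_1-\xi_2|\gtrsim\lambda^{1-2\theta}$ and $\xi_1^2+\xi_2^2\gtrsim\lambda^{2-2\theta}$. By \eqref{three}, so is the term of order one. It remains to bound
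\begin{equation}\label{quartic}
\E\iint\eta_h(s)\,W''''(S(s)u_{\leq A})\big[v(s),v(s),Jz_I(s),z_{I'}(s)\big]\,dx\,ds,
\end{equation}
where $v(s)=S(s)v$ and $z_I(s)=S(s)\pi_Iz_\pm$. The direct bound $A^{-1}\sM$ just fails. We split the integral smoothly into the regions $w_\pm\lesssim\lambda^{-1.05}$ and $w_\pm\gtrsim\lambda^{-1.05}$.

In the first region, we replace $v$ by $\tilde v$ and use Lemma \ref{lem:skorokhod}. Here $\|e\|_\infty\lap A^{-1}$. The middle and third terms contribute $\lap\lambda^{-1.05}(\lambda^{1/2}A^{-1/2}+\lambda A^{-1})\sM$, as required.

In the second region, we integrate by parts in $u$. Write $v=v'+v''$, where $v'$ has frequencies within distance $2|I'|$ of $I'$, and $v''$ has frequencies at distance at least $|I'|$ from $I'$.

Consider first the term with two factors $v'$. Three of its frequencies equal $\xi'+O(|I'|)$, where $\xi'\in I'$. By the first condition in Lemma \ref{lem:coeff}(iii), the frequency in $I$ equals $j\xi'+O(|I'|)$ with $j\in\{\pm1,\pm3\}$. The separation of $I$ and $I'$ excludes $j=1$. In the other cases, the time frequency has size $(j^2-j)|\xi'|^2+O(|\xi'||I'|)\gtrsim\lambda^{2-2\theta}$. Hence this term is negligible.

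Every other term contains a factor $v''$. We write $v''(s)=S(s)t(k)\jk^2u$, where $t$ is a real symbol of size $O(A^{-2})$ which varies on scales $\gtrsim A$. For any function $\Xi$,
\[
\E[v''(s,x)\,\Xi]=\E\big[\big(S(s)t(k)\nabla\Xi\big)(x)\big]-\E\big[\big(S(s)t(k)\nabla V\big)(x)\,\Xi\big].
\]
The last term contributes $\lap A^{-5/2}Mh^{1/2}\sM$ to \eqref{quartic}. If the derivative falls on a linear function of $u$, it produces a constant $O(A^{-1})$, independent of $s$ and $x$. If it falls on the argument of $W''''$, the contribution is therefore $\lap A^{-3/2}\sM$. If it falls on the other factor $v$, we obtain a term of order zero, which is negligible as above.

Finally, suppose that the derivative falls on $z_I$ or $z_{I'}$. For a two-tensor $Y$, we define the matrix-valued function
\[
EY(s,x)=\big(S(s)\otimes S(s)\,Y\big)(x,x).
\]
Since $\nabla z_\pm=(w_\pm^{-1})_2Z_{\pm\pm}$, the pair formed by $v''$ and $z_I$ is replaced by $w_\pm^{-1}EY$, where $Y=\pi_I(k_1)t(k_2)Z_{\pm\pm}$. The same holds with $I'$ in place of $I$. Moving $w_\pm^{-1}$ past $S(s)t(k)$ changes the symbol by $O(A^{-2}Mh)$. This is harmless, because $\|EY(s)\|_{L^2_x}\lesssim\lambda^{1/2}\|Y\|_{L^2}$. We will show that, apart from a term which cancels,
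\begin{equation}\label{Ebound}
\Big(\E\int\eta_h(s)\|EY(s)\|_{L^2_x}^2ds\Big)^{1/2}\lesssim\lambda^{0.375}A^{-2}\|Z\| .
\end{equation}
The contribution to \eqref{quartic} is then $\lap\lambda^{1.05}\lambda^{0.375}A^{-5/2}\sM\leq\lambda^{-1.04}\sM$.

To prove \eqref{Ebound}, we decompose $Y$ according to the eigenvalue of $J\otimes J$. For the eigenvalue $-1$, the function $EY$ has space-time frequency $(\xi_1+\xi_2,\xi_1^2+\xi_2^2)$. For the eigenvalue $+1$, it has frequency $(\xi_1-\xi_2,\xi_1^2-\xi_2^2)$. In both cases, the Jacobian is $2|\xi_1-\xi_2|$. On the region $|\xi_1-\xi_2|\geq\lambda^{0.7}$, Plancherel's theorem thus gives the constant $(h\lambda^{0.7})^{-1/2}=\lambda^{0.375}$. By the definition of $v''$, this settles the case in which the derivative falls on $z_{I'}$.

It remains to treat $z_I$ and the region $|\xi_1-\xi_2|<\lambda^{0.7}$. For the eigenvalue $-1$, the Cauchy--Schwarz inequality in $\xi_1-\xi_2$ gives the constant $\lambda^{0.35}$. For the eigenvalue $+1$, we replace $\pi_I(\xi_1)t(\xi_2)$ by its symmetrization. The error gives the constant $\lambda^{1/2}\lambda^{0.7}A^{-1}\leq\lambda^{0.375}$. After this replacement, $Y$ is a symmetric tensor. Hence $EY(s,x)$ is a symmetric $2\times2$ matrix which commutes with $J$, and so it is a multiple of the identity. The factor $J$ in \eqref{quartic} turns it into an antisymmetric matrix, which is annihilated by the symmetric tensor $W''''$. This proves \eqref{claim} in case (b).

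\medskip
\emph{Case (c).} If $W^-$ is the trace-free part of $W''$, then $JW^-$ is symmetric. Thus $[m,JW^-]$ is antisymmetric, and its contributions from $(I,I')$ and $(I',I)$ cancel. We may therefore replace $W''$ by the scalar function $\phi=\frac12\operatorname{tr}W''$. Only frequencies $\lesssim\lambda^{1-2\theta}$ of $\phi(u_{\leq M})$ contribute. We decompose them dyadically into pieces of frequency $q>q_0:=\lambda^{0.47}$ and one piece of frequency $\leq q_0$, for which we put $q=q_0$.

In each piece, we replace $u_{\leq M}$ by $u_{\leq A}$, where $A=q\lambda^{\theta/2}$, and we call the result $\Phi_q$. The commutator with $m$ gains a factor $\alpha_\lambda q/\lambda$. By Lemma \ref{lem:coeff}(ii), the error has operator norm $\lap\alpha_\lambda\lambda^{-1-\theta/2}$. Each interval belongs to $O(1)$ pairs, so the sum of these errors satisfies \eqref{target}.

For $q>q_0$, the operator $\pi_I[m,J\Phi_q]\pi_{I'}$ is a difference of two blocks. Its time average is negligible, since
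\[
|\xi_1^2-\xi_2^2|\sim\lambda q\gtrsim\lambda^\theta(A^2+h^{-1}).
\]
For $q=q_0$, we apply Lemma \ref{lem:NF} to
\[
a=\pi_I\,\Phi_{q_0}\,\frac{m'(k)}{2k}\,\pi_{I'},
\]
which is $\lambda^{-2}$ times a block. On $I\times I'$, the symbol $m(\xi)-m(\xi')-(\xi^2-\xi'^2)m'(\xi')/(2\xi')$ is $(\xi-\xi')^2$ times a smooth symbol of size $O(\lambda^{-2})$. Both $\partial_x^2\Phi_{q_0}$ and the derivative of $\Phi_{q_0}$ along the linear flow are $\lap A^2$. Hence $a'+\pi_I[m,J\Phi_{q_0}]\pi_{I'}$ has operator norm $\lap\alpha_\lambda\lambda^{-2}A^2=\alpha_\lambda\lambda^{-1.06+\theta}$ on $\Omega_\lambda$. This satisfies \eqref{target} and completes the proof.
\end{proof}

\subsection{Proof of the flux estimate}

\begin{proof}[Proof of Proposition \ref{prop:flux}]
We have $|\xi\partial_Nm|+N|\partial_Nm|\lesssim1$ and $N'(X)=R^{-0.6}$. Hence, replacing $\partial_X$ in \eqref{virial} by the total derivative produces an acceptable error. We integrate \eqref{virial} against $dX/\ell$ over $[X_0,\infty)$, where $X_0\geq R$. By the Cauchy--Schwarz inequality and the spectral theorem, the term with $\cL\psi$ contributes $O(\|\cL\psi\|\|\psi\|)$. The other terms are controlled by Lemma \ref{lem:linear} and Propositions \ref{prop:Q} and \ref{prop:force}.

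The quantity $\sG^*(X)$ only involves levels above $X$. Thus the terms $\sG$ and $\sG^*$ in Definition \ref{def:acc} are absorbed by the left-hand side. Furthermore, $\int_R^\infty N^{-1.39}dX/\ell\lesssim R^{0.15}N_0^{-0.39}\leq R^{-0.04}$, so that $\sS$ is absorbed after taking the supremum over $X_0$. Using \eqref{sum}, we arrive at
\begin{equation}\label{Sbound}
\sS\lesssim R^{-0.6}+N_0^{-1-\theta/6}+\ell N_0^{-1.94}.
\end{equation}

First, let $N_0=R^{1/2-2\kappa}$. Then $\sS\lesssim R^{-1/2-2\kappa}$. By \eqref{sum}, there is an $X\in[R,2R]$ with $\sM(X)\lesssim\ell R^{-1}\log R$. At this level, $\sF\lesssim R^{-1/2-2\kappa}\log R$. For $\sigma\geq R^{-9}$, the estimate \eqref{flux1} follows from the first part of \eqref{fluxS}. For $\sigma<R^{-9}$, both \eqref{flux1} and \eqref{flux2} follow from the second part.

Next, let $N_0=R$, so that $\sS\lesssim R^{-0.6}$. Let $\sigma\geq R^{-9}$. Since $m^2\leq|\xi|/R$, the estimate \eqref{flux1} and Lemma \ref{lem:weighted} give $|\sB(X_\sigma)|\lesssim(\ell/R)^{1/2}R^{-1/2}\sigma^{-1/5}$. Therefore $\sJ(X_\sigma)\lesssim R^{-0.6}\sigma^{-1/5}$. As $N(X_\sigma)\sim R$, this implies \eqref{flux2}.
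\end{proof}

\section{Localized Galilean boosts}\label{sec:boost}

We fix $\psi$ and $X$ as in Proposition \ref{prop:flux}, and we keep the notation $f=P_1\psi$ and $z_\sigma=DP_\sigma\psi$. The potential $W$ is again the one from Subsection \ref{sec:trunc}. Let $\cT$ and $\mathcal R$ be the derivatives along the vector fields $\partial_xu$ and $Ju$. We assume in addition that $\|\mathcal R\psi\|\lesssim1$. Since $\mathcal R$ commutes with $P_1$, we then have $\|\mathcal Rf\|\lesssim1$.

Let $\vartheta(x)=vx\chi(x/(10R))$ and $T_yu=u(\cdot+y)$. We consider the maps
\begin{equation}\label{maps}
\Psi u=T_{y'}\big(e^{i\vartheta}T_yu\big),\qquad|v|\leq R^{-\frac12-\frac\kappa4},\qquad|y|,|y'|\leq R^\kappa .
\end{equation}
This class is closed under inversion. With $\beta=\vartheta'(\cdot-y)$ and $U=V\circ\Psi-V$, we have
\[
H\circ\Psi-H=\int\beta\,\Im(\bar u\,du)+\frac12\int\beta^2|u|^2dx+U .
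\]
The first integral is an It\^o integral. Let $\cD=e^{H-H\circ\Psi}$. By Girsanov's theorem and the translation invariance of $\gamma$, the operator $\cU_\Psi F=\sqrt\cD\,(F\circ\Psi)$ is unitary on $L^2(\nu)$. We write $\cU_v$ for pure boosts and $\cV_y$ for pure translations. Both are one-parameter groups, and $\cU_\Psi=\cV_y\cU_v\cV_{y'}$.

\begin{lemma}[The density]\label{lem:density}
For all fixed $r<\infty$ and $j\geq0$, we have
\[
\|\cD\|_{L^r}\lesssim1,\qquad\|\sqrt\cD-1\|\lesssim R^{-\kappa/4},\qquad\|K^j\nabla U\|_{L^r_uL^2_x}+\|\cT\log\cD\|_{L^r}\lesssim R^{-0.9}.
\]
Furthermore, $\|w^{-1}\nabla U\|_{L^r_uL^2_x}\lesssim R^{-10}$.
\end{lemma}

\begin{proof}
Since $W$ is radial, the boost changes $V$ only through its commutator with $\Sigma$. This produces errors $O(\varepsilon R^C)$, and $\varepsilon\leq e^{-R^2}$. A translation changes $W$ only in the region $|x|\geq R^2/2$. Together with \eqref{Wbound}, this gives the bounds on $\nabla U$ and $\cT U$.

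For a pure translation, $U$ has Lipschitz constant $O(R^{-0.9})$ and $\E e^{-U}=1$. By \eqref{BL}, the variable $R^{0.9}U$ has bounded exponential moments. Next, let $\beta_0$ be a smooth function with $|\beta_0|\leq1$, integral zero, and support in $|x|\lesssim R$. By \eqref{BL} and Jensen's inequality, $cR^{-1}\int\beta_0^2|u|^2$ has a bounded exponential moment. The densities of the boosts with $\beta=\pm cR^{-1/2}\beta_0$ have expectation one. By the Cauchy--Schwarz inequality, $c'R^{-1/2}|\int\beta_0\Im(\bar u\,du)|$ then has a bounded exponential moment as well. We apply this to multiples of $\beta$ and $\partial_x\beta$, which have size $O(|v|)$ and $O(|v|/R)$. The remaining claims follow.
\end{proof}

\begin{lemma}[The localization error]\label{lem:pairing}
For all $\Psi$ as in \eqref{maps}, we have $|\la\cL f,\cU_\Psi f\ra|\lesssim R^{-1/2-\kappa}$.
\end{lemma}

\begin{proof}
Let $G=\cU_\Psi f$. All moments of $G$ are bounded. By \eqref{duhamel},
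\begin{equation}\label{p1}
|\la\cL f,G\ra|\lesssim R^{-1}+\int_0^1|\la(\bar g+Q)z_\sigma,P_\tau DG\ra|\,d\sigma .
\end{equation}
We have
\[
DG=\sqrt\cD\,D(f\circ\Psi)-\tfrac12Gw\nabla U-\tfrac12\Xi,\qquad\Xi=Gw(\beta k+k\beta+\beta^2)u .
\]
By a change of variables, the first term has flux norm $O(\|z\|_\fl)$. By \eqref{flux1}, it contributes $O(R^{-1/2-\kappa})$. By Lemmas \ref{lem:weighted} and \ref{lem:density}, $\|P_\tau(Gw\nabla U)\|_\fl\lesssim\tau^{-1/2}R^{-0.9}$, which suffices for the second term.

We decompose $\Xi=\sum_{\rho,\lambda}\pi_\lambda\chi_\rho\Xi$, where $\rho$ and $\lambda$ are dyadic and $\chi_\rho$ localizes to $w\sim\rho$. This region has length $O(\ell)$, and only $O(R/\ell)$ values of $\rho$ occur. By \eqref{BL},
\[
\|\pi_\lambda\chi_\rho\Xi\|\lesssim|v|\rho(\lambda\ell)^{1/2}.
\]
Let $\Xi_j$ be the sum of the pieces with $\rho\lambda=2^j$. These pieces are almost orthogonal. For each $j$, we use either the boundedness of $P_\tau$ or two applications of \eqref{gain}, which gain the factor $\tau^{-1}4^{-j}$. Note that $\sum_j\min(2^j,\tau^{-1}2^{-j})\lesssim\tau^{-1/2}$. Let $\Xi^{\mathrm{lo}}$ and $\Xi^{\mathrm{hi}}$ be the parts with $\lambda\leq R^{10}$ and $\lambda>R^{10}$. Up to factors $R^{C\delta}$, we obtain
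\[
\|P_\tau\Xi^{\mathrm{lo}}\|_\fl\lesssim\tau^{-1/2}|v|\ell^{1/2},\qquad
\|P_\tau\Xi^{\mathrm{hi}}\|_\fl\lesssim\tau^{-1/2}|v|(R/\ell)^{1/2},\qquad
\|P_\tau\Xi^{\mathrm{hi}}\|\lesssim\tau^{-1/2}R^{-4}.
\]
We pair $\Xi^{\mathrm{lo}}$ with \eqref{flux1}. For $\Xi^{\mathrm{hi}}$, the last bound disposes of $Qz_\sigma$ and $\bar g\mathbf 1_{|k|<R}z_\sigma$, and we use \eqref{flux2} for the rest. The total contribution to \eqref{p1} is
\[
\lesssim R^{C\delta}|v|\big(R^{-1/4}\ell^{1/2}+R^{-0.3}(R/\ell)^{1/2}\big)+R^{-2}\lesssim R^{-0.52}.\qedhere
\]
\end{proof}

\begin{proposition}[Approximate translation invariance]\label{prop:boost}
If $|v|\geq R^{-1/2-\kappa/2}$ in \eqref{maps}, then
\[
\big|\partial_y\la f,\cV_y\cU_v\cV_{y'}f\ra\big|\lesssim R^{-\kappa/2}.
\]
\end{proposition}

\begin{proof}
Let $\tilde f=f\circ\Psi$. For a vector field $\mathcal Y$, we put $\mathcal I(\mathcal Y)=\E[\sqrt\cD\,(f\cdot\mathcal Y\tilde f-\tilde f\cdot\mathcal Yf)]$. Since $\cT$ is skew-symmetric with respect to $\gamma$,
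\[
\partial_y\la f,\cU_\Psi f\ra=\tfrac12\mathcal I(\cT)+\tfrac14\E\big[\sqrt\cD\,f\cdot\tilde f\ \cT\log\cD\big]=\tfrac12\mathcal I(\cT)+O(R^{-0.9}).
\]
Let $\cX$ be the Hamiltonian vector field of $H\circ\Psi-H$. Since $\Psi$ is symplectic, $(\cL+\cX)\tilde f=(\cL f)\circ\Psi$. The measure $\sqrt\cD\,d\nu$ is the Gibbs measure of $\frac12(H+H\circ\Psi)$. By integration by parts, $2\cL+\cX$ is skew-symmetric with respect to this measure. It follows that
\[
\mathcal I(\cX)=2\la\cL f,\cU_\Psi f\ra+2\la\cL f,\cU_{\Psi^{-1}}f\ra=O(R^{-1/2-\kappa}),
\]
where we used Lemma \ref{lem:pairing}. On the other hand, $\cX=-2v\cT+v^2\mathcal R+\cX'$, where $\cX'$ is the derivative along
\[
J\big((\beta-v)k+k(\beta-v)+\beta^2-v^2\big)u+J\nabla U .
\]
Since $\beta=v$ on $|x|\leq9R$,
\[
|\cX'f|\lesssim\|\jk wz\|_{L^2_x}\|\mathbf 1_{|x|\geq9R}w^{-2}u\|_{L^2_x}+\|z\|_{L^2_x}\|w^{-1}\nabla U\|_{L^2_x}.
\]
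After a change of variables, the same bound applies to $\cX'\tilde f$. As $X\leq2R$, we obtain $\mathcal I(\cX')=O(R^{-10})$. Finally, $\mathcal I(\mathcal R)=O(1)$. Hence $|v||\mathcal I(\cT)|\lesssim R^{-1/2-\kappa}$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
We may assume that $T$ is large and that $|F|\leq\frac12$. We put $R=T$.

\emph{Step 1: The truncated equation.} We first smooth the observable. We average $u$ against Gaussians of width $R^{-1}$, centered on a grid of spacing $R^{-1}$ in $[-r,r]$, and interpolate linearly. We then apply $F$, mollify in these finitely many variables, and subtract the mean. This gives a regular function $F_0$ with $|F_0|\leq1$, $\E F_0=0$, and
\[
\|F-\E F-F_0\|\lesssim R^{-1/3},\qquad\|e^{|x|}\nabla F_0\|_{L^1_x}\lesssim1,\qquad\|e^{|x|}\nabla F_0\|_{L^2_x}\lesssim R^{1/2}.
\]
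Let $\tilde\Phi_t$ be the flow of \eqref{truncNLS}, and define
\[
\psi=R^{-2}\int_0^R\!\!\int_0^Re^{-i\omega(t-t')}F_0\circ\tilde\Phi_{t-t'}\,dt\,dt'.
\]
By Duhamel's formula, the derivatives of $\psi$ have Gaussian decay in space, so $\psi$ is regular. Moreover, $|\psi|\leq1$, $\|\cL\psi\|\lesssim R^{-1}$, and $\|\mathcal R\psi\|\leq\|\mathcal RF_0\|\lesssim1$. Thus Section \ref{sec:boost} applies.

Let $Y=\lfloor R^{\kappa/4}\rfloor$ and $v_j=jR^{-1/2-\kappa/2}$, and define
\[
\bar\cV=\frac1{2Y}\int_{-Y}^Y\cV_y\,dy,\qquad\varphi=f-\bar\cV f .
\]
By Proposition \ref{prop:boost}, we have $|\la\varphi,\cU_{v_j}\varphi\ra|\lesssim R^{-\kappa/4}$ for $1\leq|j|\leq Y$. Consequently,
\[
\Big\|\frac1Y\sum_{j=1}^Y\cU_{v_j}\varphi\Big\|\lesssim R^{-\kappa/8}.
\]
By Lemma \ref{lem:density}, $\|\cU_{v_j}F_0-F_0\|\lesssim R^{-\kappa/4}$. Since $\cU_{v_j}$ is unitary, it follows that $|\la\varphi,F_0\ra|\lesssim R^{-\kappa/8}$.

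Next, Lemma \ref{lem:density} and the variance bound in \eqref{BL} give $\|\bar\cV F_0\|\lesssim R^{-\kappa/4}+Y^{-1/2}$. We also have $\|P_1F_0-F_0\|\leq\|DF_0\|\lesssim R^{1/2}e^{-R/\ell}$. Altogether,
\begin{equation}\label{truncbound}
\begin{aligned}
\Big\|\frac1R\int_0^Re^{-i\omega t}F_0\circ\tilde\Phi_t\,dt\Big\|^2&=\la\psi,F_0\ra\\
&=\la\varphi,F_0\ra+\la f,\bar\cV F_0\ra+\la\psi,F_0-P_1F_0\ra\lesssim R^{-\kappa/8}.
\end{aligned}
\end{equation}
This estimate is uniform in $\omega$ and in $L\geq R^2$.

\emph{Step 2: Removing the truncation.} Let $u_{R,L}$ be the solution of \eqref{truncNLS} with initial law $\nu_{R,L}$, and let $u_L=u_{\sqrt L,L}$. We have $|W'(z)|\lesssim|z|^p$. The equation, stationarity, and \eqref{BL} therefore bound all moments of a space-time H\"older norm of $u_{R,L}$ on unit squares, uniformly in $R$, $L$, and the square. This is the argument of \cite[Proposition 4.2]{BS25}. Hence the laws of $u_L$ are tight, and every limit point as $L\to\infty$ is a stationary solution of \eqref{NLS}. Its fixed-time law is $\mu$. Indeed, the potentials are convex and converge locally to $|z|^{p+1}/(p+1)$, so the coupling argument of \cite[Lemma 3.14]{BS25} applies.

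Now fix $R$, and let $L\geq R^2$. The potentials defining $u_{R,L}$ and $u_L$ agree on the set where $|\Sigma u(x)|\leq c\Lambda(x)$ for all $x$, with $\Lambda$ corresponding to $R$. Thus the two Gibbs measures agree after conditioning on this set, and the two flows agree until they leave it. By the moment bounds and a union bound, either solution leaves this set during $[0,R]$ with probability $O(R^{-10})$. The laws of the two trajectories on $[0,R]$ therefore differ by $O(R^{-10})$ in total variation. Transferring \eqref{truncbound} to $u_L$ and letting $L\to\infty$ proves \eqref{twisted} with $c=\kappa/8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $p\in\{3,5\}$. We use the following consequence of \cite{BS25}: two continuous solutions of \eqref{NLS} on the same probability space, which have law $\mu$ at every time and agree at time zero, agree almost surely. Indeed, the proofs of \cite[Propositions 4.1 and 4.2, Lemma 5.2]{BS25} only require the equation and the fixed-time laws. They show that, for every $T$, the pair almost surely belongs to the good event of \cite[Definition 5.1]{BS25} for all large $R$. On this event, the deterministic estimate \cite[Lemma 5.5]{BS25} bounds the localized mass of the difference by $O_T(R^{-1/2})$, and we let $R\to\infty$.

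Applying this to two conditionally independent copies shows that the solution in \cite[Theorem 1.1]{BS25} is a measurable function of its initial data. This defines $\Phi_t$, and the group property follows from uniqueness. For the same reason, the field in Theorem \ref{thm:all} satisfies $u(t)=\Phi_t(u(0))$.

Let $F$ be a local observable with mean zero, and let $\sigma_F$ be its spectral measure for the Koopman group. By \eqref{twisted}, every interval $I$ of length $T^{-1}$ satisfies $\sigma_F(I)\lesssim T^{-c}$. Local observables are dense in $L^2(\mu)$. Hence the Koopman group has no eigenfunctions other than the constants, which means that the flow is ergodic and weakly mixing. The convergence of time averages follows from Birkhoff's theorem.

Finally, for any $a\in L^2([0,T])$, the Plancherel--P\'olya inequality gives
\[
\Big\|\int_0^Ta(t)\,F\circ\Phi_t\,dt\Big\|_{L^2(\mu)}^2=\int\Big|\int_0^Ta(t)e^{i\omega t}dt\Big|^2d\sigma_F(\omega)\lesssim T^{1-c}\|a\|_{L^2}^2 .
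\]
By duality, this is \eqref{cesaro}.
\end{proof}

\end{document}
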